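\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=3pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B^n}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\S}{\mathbb S}
\renewcommand{\tilde}{\widetilde}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\Lg}{\mathcal L_g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Codimension four regularity for the relaxed energy]
{Codimension four regularity for minimizers\\ of the relaxed energy in $W^{1,2}(\B;\S^2)$}
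\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider maps from $\mathbb B^n$, $n\ge4$, into $\mathbb S^2$ or $\mathbb{CP}^m$, with smooth boundary values. We prove that the Dirichlet energy attains its infimum among the maps which have a $W^{1,2}$ Hopf lift, and that minimizers are smooth outside a set of dimension at most $n-4$. We deduce that minimizing sequences of smooth maps do not concentrate, and that the known bound $n-2$ for the singular set of minimizers of the relaxed energy can be lowered to the optimal value $n-4$.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

We identify $\CP^m$ with the set of rank-one orthogonal projections of $\C^{m+1}$, endowed with the Hilbert--Schmidt metric. Then $\CP^1$ is a round sphere $\S^2$, and the Hopf fibration $h\colon\S^{2m+1}\to\CP^m$ is given by $h(Z)=ZZ^*$.

Let $g\colon\partial\B\to\CP^m$ be smooth. A minimizer of $E(u):=\frac12\int_{\B}|\nabla u|^2$ among all $W^{1,2}$ extensions of $g$ is smooth outside a set of dimension at most $n-3$ \cite{SU82,SU83}. Such singularities may lower the energy even when $g$ has smooth extensions \cite{HL}. Minimizing among smooth maps instead leads to the \textit{relaxed energy} \cite{BBC,GMS}
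\[
\overline E(u):=\inf\Big\{\liminf_{k\to\infty}E(u_k)\colon u_k\in C^\infty(\overline{\B};\CP^m),\ u_k=g\text{ on }\partial\B,\ u_k\rightharpoonup u\text{ in }W^{1,2}\Big\}.
\]
A minimizing sequence of smooth maps could concentrate along a set of dimension $n-2$, and the existing theory \cite{GMS,Lin,GHY} shows only that minimizers of $\overline E$ are smooth outside such a set. It leaves open whether concentration takes place, whether the limit has topological singularities, and how large its singular set really is; see \cite[\textsection4]{Brezis} and \cite[Open Problem 4]{Riv26} for the three-dimensional form of these questions. In this paper we answer them for $n\ge4$, where singularities cannot in general be avoided.

Since $n\geq4$, circle bundles over $\partial\B$ are trivial, so $g=h\circ\hat g$ for some smooth $\hat g$. The class
\[
\Lg:=\big\{h\circ\hat u\colon \hat u\in W^{1,2}(\B;\S^{2m+1}),\ \hat u=\hat g\text{ on }\partial\B\big\}
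\]
contains $g(x/|x|)$ and does not depend on the choice of $\hat g$. The energy of $h\circ\hat u$ does not control that of $\hat u$, so the direct method does not apply in $\Lg$. Our main result is that minimizing sequences are nevertheless compact.

\begin{theorem}\label{thm:main}
Let $n\ge4$, $m\ge1$ and $g\in C^\infty(\partial\B;\CP^m)$. Every minimizing sequence for $E$ in $\Lg$ has a subsequence which converges strongly in $W^{1,2}$ to a minimizer $u\in\Lg$. Every such minimizer is a stationary harmonic map, and is smooth in $\overline{\B}\setminus\Sigma$ for a compact set $\Sigma\subset\B$ with
\begin{equation}\label{eq:dim}
\dim_{\mathcal H}\Sigma\le n-4\,.
\end{equation}
\end{theorem}

In particular, the Dirichlet problem for harmonic maps into $\S^2$ always has a stationary solution satisfying \eqref{eq:dim}, one dimension better than what energy minimizing maps provide. When $g$ has a smooth extension, we obtain the following.

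\begin{theorem}\label{thm:relaxed}
Let $n\ge4$ and assume that $g$ extends smoothly to $\overline{\B}$.
\begin{enumerate}
\item Minimizing sequences of smooth extensions of $g$ are strongly precompact in $W^{1,2}$, and the minimizers of $\overline E$ are exactly the minimizers of Theorem~\ref{thm:main}. In particular they satisfy \eqref{eq:dim} and are strong limits of smooth maps.
\item For $m=1$ and every $n\ge4$, there is such a $g$ for which the singular set of every minimizer of $\overline E$ has positive $\mathcal H^{n-4}$-measure.
\end{enumerate}
\end{theorem}

Our starting point is the note of Guerra, Lamy and Zemas \cite{GLZ}, which builds on \cite{HR}. They lift an approximating sequence in Coulomb gauge, and show that the limiting lift is in $W^{1,2}$ when the pullback of the area form has a primitive in $L^2$. There, the existence of this primitive is an assumption. Here we derive it from minimality. We add a small multiple of the $L^2$ energy of the gauge to $E$, which enforces the Coulomb condition, and we allow the lift $\Phi$ to take values in a sphere of large dimension. If $F$ is the energy density, $T$ the stress tensor and $U$ the Newtonian potential of $\zeta F$, then testing the second variation with
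\[
\zeta\,\partial_l\Phi-(\partial_lU)\,\Phi\,,\qquad l=1,\dots,n,
\]
gives, up to lower order terms,
\[
2\int U\,T:\nabla^2\zeta\le\int|\nabla\zeta|^2|\nabla\Phi|^2\,.
\]
For a slightly convex $\zeta$, this bounds the gauge in $L^2$. When $\zeta$ is the potential of a measure carried by $\Sigma$, it gives \eqref{eq:dim}. Both choices require us to exclude concentration near $\partial\B$ first, and this is where the convexity of the ball enters.

Several ingredients have precedents. Other regularizations of $\overline E$ appear in \cite{GHY} and, with an auxiliary gauge field, in \cite{Riv26}. Stability in spheres of large dimension is exploited in \cite{SU84,KS}, and derivatives of the map serve as test fields in \cite{Xin,Riv23}. Lemma~\ref{lem:crofton} is an averaging argument in the spirit of \cite{CG}; a related reduction from $\CP^m$ to $\CP^1$ is used in \cite{GGZ}. For the relaxed problem in classes of axially symmetric maps, where our variations are not admissible, see \cite{HLP,Mar,DWW}.

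\section{Preliminaries}

\subsection{Some basic facts about lifts}

We regard $\C^{m+1}\subset\C^N\subset\ell^2$ and write $\la\cdot,\cdot\ra$ for the \textit{real} scalar product. Repeated indices are summed, and $1$-forms are identified with vector fields. To $\Phi\in W^{1,2}(\B;\S^{2N-1})$ we associate its gauge and its horizontal energy density,
\[
a=a(\Phi):=\la i\Phi,d\Phi\ra\,,\qquad e=e(\Phi):=|d\Phi-ia\Phi|^2\,.
\]
They satisfy
\begin{equation}\label{eq:basic}
|\nabla\Phi|^2=e+|a|^2\,,\qquad e=\tfrac12|\nabla(\Phi\Phi^*)|^2\,,\qquad |da|\le e\,.
\end{equation}
Here $|da|^2=\sum_{j<l}(\partial_ja_l-\partial_la_j)^2$. The inequality holds because $da=2\sum_\alpha\operatorname{Re}\xi^\alpha\wedge\operatorname{Im}\xi^\alpha$, where $\xi^\alpha$ are the components of $d\Phi-ia\Phi$.

Let $\Gamma>0$ be the fundamental solution of $-\Delta$ in $\R^n$. For a $2$-form $\alpha$ and a function $q\ge0$, both in $L^2$ and compactly supported, we have
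\begin{align}
\int|d^*(\Gamma*\alpha)|^2&\le\int|\alpha|\,(\Gamma*|\alpha|)\,,\label{eq:coulomb}\\
\|\nabla\Gamma*q\|_{L^4}^2&\le C\|q\|_{L^2}\ \sup_{x,r}\ r^{2-n}\int_{B_r(x)}q\,.\label{eq:hedberg}
\end{align}
The first inequality follows from $\int|\nabla\Gamma*\alpha|^2=\int\alpha\cdot(\Gamma*\alpha)$. The second is Hedberg's argument \cite{Hed}: if $\Lambda$ denotes the supremum and $\mathcal Mq$ the maximal function, then $|\nabla\Gamma*q|\le C(r\mathcal Mq+\Lambda/r)$ for all $r>0$, hence $|\nabla\Gamma*q|^2\le C\Lambda\mathcal Mq$.

Set $E_g:=\inf_{\Lg}E$. Enlarging the target does not lower this infimum.

\begin{lemma}\label{lem:crofton}
If $N\ge m+1$ and $\Phi\in W^{1,2}(\B;\S^{2N-1})$ equals $\hat g$ on $\partial\B$, then $\int_{\B}e(\Phi)\ge E_g$.
\end{lemma}

\begin{proof}
Write $Z=(Z',Z'')\in\C^{m+1}\times\C^{N-m-1}$. Let $\gamma\in\C^{m+1}$ and $K\in\C^{(m+1)\times(N-m-1)}$ have independent standard complex Gaussian entries, and set $LZ:=|\gamma|Z'+KZ''$. The law of $KZ''$ is unitarily invariant, so $|LZ|$ has the same law as $\big||Z'|\gamma+KZ''\big|$, that is, as $|Z||\gamma|$. Hence
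\[
\mathbb E|LZ|^{-2}=c|Z|^{-2}\,,\qquad\mathbb E\log|LZ|^2=\log|Z|^2+c'\,,
\]
with finite constants $c,c'$. By the first identity, almost surely $L\Phi\neq0$ a.e.\ and $|\nabla\Phi|/|L\Phi|\in L^2$. Thus $\Psi:=L\Phi/|L\Phi|$ belongs to $W^{1,2}(\B;\S^{2m+1})$ and equals $\hat g$ on $\partial\B$. A direct computation gives
\[
e(\Psi)=\sum_l\partial_t\partial_{\bar t}\big|_{t=0}\log|L(\Phi+t\partial_l\Phi)|^2\,,\qquad t\in\C\,.
\]
The functions of $t$ appearing here are subharmonic, so their Laplacians at $0$ are limits of nonnegative mean value quotients. Fatou's lemma and the second identity give $\mathbb E\,e(\Psi)\le e(\Phi)$. Therefore $E_g\le\mathbb E\int e(\Psi)\le\int e(\Phi)$.
\end{proof}

\subsection{Known regularity results}

By the density of a map at a point $x$ we mean the limit, as $r\to0$, of $r^{2-n}$ times its energy in $B_r(x)$.

\begin{theorem}\label{thm:known}
\leavevmode
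\begin{enumerate}
\item \cite{SU82,SU83} Consider a map into a closed manifold which minimizes the Dirichlet energy plus a smooth potential, with smooth boundary values. It is smooth near the boundary. If $x$ is a singular point, then there are $3\le j\le n$ and a nonconstant smooth harmonic map on $\S^{j-1}$ whose homogeneous extension to $\R^j\times\R^{n-j}$ is minimizing, and has density at $0$ no larger than the density of the map at $x$.
\item \cite{SU84} For $N$ large enough, the singular set of an energy minimizing map into the round sphere $\S^{2N-1}$ is $\mathcal H^{n-4}$-negligible.
\item \cite{Luck} Let a sphere-valued map minimize an integral whose integrand is smooth, convex and of quadratic growth in the gradient, and equal to $|\nabla\Phi|^2+o(|\nabla\Phi|^2)$ uniformly as $|\nabla\Phi|\to\infty$. Its blow-up sequences with locally bounded energy subconverge strongly in $W^{1,2}_{\rm loc}$ to energy minimizing maps. If $r$ and $r^{2-n}\int_{B_{2r}(x)}|\nabla\Phi|^2$ are small, then the map is continuous with small oscillation in $B_r(x)$.
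\end{enumerate}
\end{theorem}

At the boundary we will also use the following form of \cite[Theorem 2.1]{BKR}.

\begin{proposition}\label{prop:BKR}
Let $\lambda\ge0$ be a Radon measure on an open subset of $\R^d$, and let $S$ be a bounded field of nonnegative symmetric matrices with $|\int S:\nabla^2f\,d\lambda|\le C\|f\|_{C^1}$ for all test functions $f$. Then $(\det S)^{1/d}\lambda$ is absolutely continuous with respect to Lebesgue measure.
\end{proposition}

\subsection{A penalized problem for the lift}

Let $\kappa\in(0,1)$, $\tau\in[0,\kappa^2/8]$ and $\sigma\in(0,1]$. Let $W$ be a smooth field of Hermitian $N\times N$ matrices on $\overline{\B}$ with
\begin{equation}\label{eq:W}
0\le W\le\sigma I\,,\qquad|\nabla W|\le\sigma\,.
\end{equation}
For $\Phi\in W^{1,2}(\B;\S^{2N-1})$ with $\Phi=\hat g$ on $\partial\B$, we set
\[
\mathcal E_\tau(\Phi):=\int_{\B}F+\la W\Phi,\Phi\ra\,,\qquad F:=|\nabla\Phi|^2-H(a)\,,\qquad H(a):=(1-\kappa)\int_0^{|a|^2}\frac{ds}{(1+s)^{\tau}}\,.
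\]
We have $0\le\nabla^2H\le2(1-\kappa)I$ and $\kappa|\nabla\Phi|^2\le e+\kappa|a|^2\le F\le|\nabla\Phi|^2$, so minimizers exist.

We are interested in the case $\tau=0$. Then $F=e+\kappa|a|^2$ is the energy density for the Berger metric on $\S^{2N-1}$, in which the Hopf fibers are shrunk by the factor $\sqrt\kappa$. The parameter $\tau$ only serves to produce a minimizer of $\mathcal E_0$ in $W^{1,4}_{\rm loc}$. Constants $C_\kappa$ depend only on $\kappa$ and $n$.

Let $\Phi$ be a minimizer of $\mathcal E_\tau$ and set
\[
A:=\tfrac12\nabla H(a)=(1-\kappa)(1+|a|^2)^{-\tau}a\,,\qquad D:=\nabla-iA\,,\qquad V:=|D\Phi|^2\le|\nabla\Phi|^2\,.
\]
Since $H$ is convex, $\Phi$ also minimizes $\Psi\mapsto\int|D\Psi|^2+\la W\Psi,\Psi\ra$, with $A$ kept fixed. Hence
\begin{equation}\label{eq:EL}
-D_jD_j\Phi=V\Phi+f\,,\qquad f:=\la W\Phi,\Phi\ra\Phi-W\Phi\,.
\end{equation}
Here $|f|\le\sigma$, and $f$ is orthogonal to $\Phi$ and to $i\Phi$. Taking the product with $i\Phi$ gives
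\begin{equation}\label{eq:div}
\dv(a-A)=0\,,
\end{equation}
which for $\tau=0$ is the Coulomb condition $\dv a=0$.

Let $Q(\psi):=\int|D\psi|^2-V|\psi|^2$. We claim that
\begin{equation}\label{eq:stab}
Q(\psi)\ge-\int\Big(\frac2N|\nabla\Phi|^2+\sigma\Big)|\psi|^2\qquad\text{for all }\psi\in C_c^\infty(\B;\C)\,.
\end{equation}
Indeed, let $\Pi$ be the real orthogonal projection onto $\Phi^\perp$, and let $\xi_v:=\Pi(\psi v)$ for $v$ in a real orthonormal basis of $\C^N$. The second variation gives $Q(\xi_v)\ge-\sigma\int|\xi_v|^2$. Since
\[
D\xi_v=\Pi\big((D\psi)v\big)-\la\psi v,\Phi\ra D\Phi-\la\psi v,D\Phi\ra\Phi\,,
\]
we have $\sum_v|D\xi_v|^2\le2N|D\psi|^2+3V|\psi|^2$, while $\sum_v|\xi_v|^2=(2N-1)|\psi|^2$. Summing over $v$ proves \eqref{eq:stab}.

\begin{lemma}\label{lem:apriori}
A minimizer of $\mathcal E_\tau$ satisfies
\begin{equation}\label{eq:morrey}
\int_{B_r(x)}|\nabla\Phi|^2\le C_\kappa r^{n-2}\qquad\text{whenever }B_{2r}(x)\subset\B\,.
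\end{equation}
If $\tau>0$ and $N$ is as in Theorem~\ref{thm:known}(ii), then $\Phi\in W^{2,2}_{\rm loc}\cap W^{1,4}_{\rm loc}$.
\end{lemma}

\begin{proof}
For \eqref{eq:morrey} we follow \cite{HKL}. Let $y(s):=\int_{B_s(x)}|\nabla\Phi|^2$. The harmonic extension of $\Phi|_{\partial B_s(x)}$ has energy at most $Cs^{(n-1)/2}y'(s)^{1/2}$. Project it onto the sphere from a point $p$, and average over $p$ in a three-dimensional ball of radius $1/2$ centered at $0$. For some $p$ the energy grows by a factor independent of $N$. Thus $\kappa y\le Cs^{(n-1)/2}(y')^{1/2}+Cs^n$. Either $\kappa y(r)\le Cr^{n}$, or $\kappa^2y^2\le Cr^{n-1}y'$ on $(r,2r)$. In both cases \eqref{eq:morrey} follows.

Let now $\tau>0$. The system \eqref{eq:EL} reads $-\partial_j(\partial_j\Phi-iA_j\Phi)=V\Phi+f-iA_jD_j\Phi$, and is uniformly elliptic with natural growth. If $\Phi$ is continuous with small oscillation in $B_{2r}(x)$, the classical difference quotient argument \cite[\textsection1.11]{Morrey} gives
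\begin{equation}\label{eq:good}
\int_{B_r(x)}|\nabla^2\Phi|^2+|\nabla\Phi|^4\le C_\kappa r^{n-4}\,.
\end{equation}
We call $B_r(x)$ good if this estimate holds.

Given a compact subset of $\B$, there are $r_0,L$ with the following property. Every ball $\overline B_r(x)$ centered in it, with $r\le r_0$, is covered by at most $L$ good balls of radius at most $r$, together with finitely many balls centered in $\overline B_r(x)$ whose radii satisfy $\sum_jr_j^{n-4}\le\frac12r^{n-4}$. Otherwise there would be counterexamples with $r\to0$ and $L\to\infty$. By \eqref{eq:morrey} and Theorem~\ref{thm:known}(iii), their blow-ups subconverge strongly to an energy minimizing map. By Theorem~\ref{thm:known}(ii), its singular set in $\overline B_1$ is covered by finitely many balls with $\sum r_j^{n-4}\le\frac12$. The rest of $\overline B_1$ is covered by finitely many balls near which the scaled energy is small. These are eventually good, a contradiction.

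Iterating the covering, we find that $|\nabla^2\Phi|^2+|\nabla\Phi|^4$ has integral at most $2LC_\kappa r^{n-4}$ over $\overline B_r(x)$ minus a closed $\mathcal H^{n-4}$-negligible set. Such a set is removable for Sobolev functions.
\end{proof}

We define the symmetric tensors $G,T$ and the vector field $b$ by
\[
G_{jl}:=\la D_j\Phi,\partial_l\Phi\ra=\la\partial_j\Phi,\partial_l\Phi\ra-A_ja_l\,,\qquad T:=FI-2G\,,\qquad b:=\la f,\nabla\Phi\ra\,.
\]
Note that $|b|\le\sigma\sqrt e$. If $\Phi\in W^{2,2}_{\rm loc}\cap W^{1,4}_{\rm loc}$, then \eqref{eq:EL} gives $\partial_jG_{jl}=-b_l+\la\partial_j\Phi,\partial_j\partial_l\Phi\ra-A_j\partial_la_j$, that is,
\begin{equation}\label{eq:stress}
\dv T=2b\,.
\end{equation}
For $\tau=0$, the tensor $G$ is the pullback of the Berger metric, so $G\ge0$, $\tr G=F$ and $\tr T=(n-2)F$.

The next inequality is our main tool.

\begin{proposition}\label{prop:key}
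Let $\Phi\in W^{2,2}_{\rm loc}\cap W^{1,4}_{\rm loc}$ minimize $\mathcal E_\tau$. Let $\zeta,\chi\in C_c^\infty(\B)$, with $\zeta\geq0$ and $\chi=1$ near $\spt\zeta$. Set
\[
U:=\Gamma*(\zeta F)\,,\qquad s:=-\nabla(\chi U)\,,\qquad J:=\int\partial_lA_j\,\big(\zeta^2\partial_la_j+a_l\,\partial_j(\zeta^2)\big)\,.
\]
Then
\begin{equation}\label{eq:key}
\int\zeta^2F^2-J-2\int T(\nabla\zeta,\nabla U)\le\int|\nabla\zeta|^2|\nabla\Phi|^2+\mathcal R\,,
\end{equation}
where
\[
\mathcal R:=\int|2\nabla\chi\cdot\nabla U+U\Delta\chi|^2+\int\Big(\frac2N|\nabla\Phi|^2+4\sigma\Big)\big(\zeta^2+\zeta^2|\nabla\Phi|^2+|s|^2\big)\,.
\]
If $\tau=0$, then
\begin{equation}\label{eq:key0}
2\int U\,T:\nabla^2\zeta\le\int|\nabla\zeta|^2|\nabla\Phi|^2-4\int U\,b\cdot\nabla\zeta+\mathcal R\,.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:hedberg} and \eqref{eq:morrey}, $s\in W^{1,2}\cap L^4$. By density, we may therefore apply \eqref{eq:stab} to each complex component of
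\[
\psi_l:=\zeta\,\partial_l\Phi+s_l\Phi\,,\qquad l=1,\dots,n\,.
\]
Note that $\sum_l|\psi_l|^2=\zeta^2|\nabla\Phi|^2+|s|^2$. We compute the three terms of $\sum_lQ(\psi_l)$, writing $Q(\cdot,\cdot)$ for the associated bilinear form.

Differentiating the weak form of \eqref{eq:EL} gives, for compactly supported $\xi\in W^{1,2}\cap L^4$,
\[
Q(\partial_l\Phi,\xi)=\int\la\partial_lf+\partial_lV\,\Phi,\xi\ra+\partial_lA_j\big(\la i\Phi,D_j\xi\ra+\la D_j\Phi,i\xi\ra\big)\,.
\]
For $\xi=\zeta^2\partial_l\Phi$, which is orthogonal to $\Phi$, the last bracket equals $\zeta^2\partial_la_j+a_l\partial_j(\zeta^2)$. Hence
\begin{equation}\label{eq:Q1}
\sum_lQ(\zeta\partial_l\Phi)=\int|\nabla\zeta|^2|\nabla\Phi|^2+J+\int\zeta^2\la\partial_lf,\partial_l\Phi\ra\,.
\end{equation}
Next, $|D(s_l\Phi)|^2=|\nabla s_l|^2+Vs_l^2$ for each $l$, and $s$ is a compactly supported gradient. Thus
\begin{equation}\label{eq:Q2}
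\sum_lQ(s_l\Phi)=\int(\dv s)^2=\int\zeta^2F^2+\int|2\nabla\chi\cdot\nabla U+U\Delta\chi|^2\,.
\end{equation}
Finally, testing \eqref{eq:EL} with $\zeta s_l\partial_l\Phi$ gives $\sum_lQ(\zeta\partial_l\Phi,s_l\Phi)=\int\zeta\,s\cdot b-2\zeta\,G:\nabla s$. We insert $2G=FI-T$ and use \eqref{eq:stress}. Since $s=-\nabla U$ and $\dv s=\zeta F$ on $\spt\zeta$, we obtain
\begin{equation}\label{eq:Q3}
2\sum_lQ(\zeta\partial_l\Phi,s_l\Phi)=-2\int\zeta^2F^2+2\int T(\nabla\zeta,\nabla U)-2\int\zeta\,s\cdot b\,.
\end{equation}
By \eqref{eq:W} we have $\la\partial_lf,\partial_l\Phi\ra\le\sigma(1+2|\nabla\Phi|^2)$ and $2\zeta|s||b|\le\sigma(\zeta^2|\nabla\Phi|^2+|s|^2)$. Adding \eqref{eq:Q1}--\eqref{eq:Q3} and using \eqref{eq:stab} proves \eqref{eq:key}.

If $\tau=0$, then $A=(1-\kappa)a$ and $\dv a=0$. Integrating by parts and using \eqref{eq:basic},
\[
J=(1-\kappa)\int\zeta^2\big(|\nabla a|^2-\partial_la_j\,\partial_ja_l\big)=(1-\kappa)\int\zeta^2|da|^2\le\int\zeta^2F^2\,.
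\]
One more use of \eqref{eq:stress} now turns \eqref{eq:key} into \eqref{eq:key0}.
\end{proof}

\begin{proposition}\label{prop:berger}
There is $N_\kappa$ such that, for all $N\ge N_\kappa$ and all $W$ as in \eqref{eq:W}, the functional $\mathcal E_0$ has a minimizer $\Phi\in W^{2,2}_{\rm loc}\cap W^{1,4}_{\rm loc}$ with
\begin{equation}\label{eq:L4}
\int_{B_r(x)}|\nabla\Phi|^4\le C_\kappa r^{n-4}\qquad\text{whenever }B_{8r}(x)\Subset\B\,.
\end{equation}
\end{proposition}

\begin{proof}
We first prove \eqref{eq:L4} for minimizers of $\mathcal E_\tau$ with $\tau>0$. By \eqref{eq:div} we have $\dv(ka)=0$, where $k:=1-(1-\kappa)(1+|a|^2)^{-\tau}\ge\kappa$. Since $|a\cdot\nabla k|\le2\tau|\nabla a|$, it follows that
\[
|\dv a|\le\tfrac\kappa4|\nabla a|\,.
\]
Moreover $|\nabla A|\le(1-\kappa)|\nabla a|$. These two inequalities, as well as \eqref{eq:morrey} and \eqref{eq:key}, persist when a small ball is rescaled to unit size. So we may assume that $B_r(x)=B_1$.

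Take $\zeta=1$ on $B_1$ with support in $B_2$, and $\chi=1$ on $B_3$ with support in $B_4$. Set $X:=\|\zeta F\|_{L^2}$ and $Z:=\|F\|_{L^2(B_4)}$. From the identity $\|\nabla(\zeta a)\|_{L^2}^2=\|d(\zeta a)\|_{L^2}^2+\|\dv(\zeta a)\|_{L^2}^2$, \eqref{eq:basic} and \eqref{eq:morrey}, we get
\[
(1-\tfrac\kappa4)\|\zeta\nabla a\|_{L^2}\le X+C_\kappa\,.
\]
As $(1-\kappa)(1-\frac\kappa4)^{-2}\le1-\frac\kappa2$, this implies $J\le(1-\frac\kappa2)X^2+C_\kappa(1+X)$. Moreover $|T|\le C_\kappa F$, and $\|s\|_{L^4}^2\le C_\kappa(1+Z)$ by \eqref{eq:hedberg}. Thus \eqref{eq:key} yields
\[
\frac\kappa2X^2\le\frac{C_\kappa}NZ^2+C_\kappa(1+Z^{3/2})\,.
\]
Given $\theta=\theta(n)>0$, for $N\ge N_\kappa$ we deduce, in the original variables,
\[
r^{4-n}\int_{B_r(x)}F^2\le\theta\,r^{4-n}\int_{B_{4r}(x)}F^2+C_\kappa\,.
\]
Fix $R<1$ and let $\Lambda$ be the supremum of the left-hand side over all $B_{8r}(x)\subset B_R$. It is finite by the proof of Lemma~\ref{lem:apriori}. Covering $B_{4r}(x)$ by $C(n)$ balls of radius $r/2$ centered in it, we find $\Lambda\le C(n)\theta\Lambda+C_\kappa$. For small $\theta$ this gives \eqref{eq:L4}.

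Now let $\tau\to0$. We have $\mathcal E_\tau\ge\mathcal E_0$ and $\mathcal E_\tau\to\mathcal E_0$ pointwise, so a weak limit of minimizers minimizes $\mathcal E_0$. It satisfies \eqref{eq:L4}, and hence belongs to $W^{2,2}_{\rm loc}$ by \eqref{eq:EL} and \eqref{eq:div}.
\end{proof}

\section{Proofs of the main theorems}

\subsection{The approximating lifts}

Let $u_k=h\circ\hat u_k$ be a minimizing sequence in $\Lg$, with $u_k\rightharpoonup u$ weakly in $W^{1,2}$. For a compactly supported smooth field $\xi$ of skew-Hermitian matrices, the lifts $e^{t\xi}\hat u_k$ are admissible. Expanding their energy in $t$ and letting $k\to\infty$ gives $\dv[u,\nabla u]=0$. Thus $u$ is weakly harmonic, and in particular $|\Delta u|\le C|\nabla u|^2$.

Choose $\kappa_k\in(0,1)$ with $\kappa_k\int|\nabla\hat u_k|^2\le1/k$, and set $t_k:=(E(u_k)-E_g+1/k)^{1/2}$. Let $w_k$ be the mollification at scale $\sqrt{t_k}$ of $u$, extended by zero. Then $W_k:=t_k(I-w_k)$ satisfies \eqref{eq:W} with $\sigma_k\to0$. Let $\Phi_k$ be the minimizer given by Proposition~\ref{prop:berger}, for some $N_k\ge N_{\kappa_k}$.

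By \eqref{eq:L4}, \eqref{eq:morrey} and \eqref{eq:hedberg}, the part of $\mathcal R$ containing the factor $2/N$ is at most $CC_\kappa/N$. Here $C$ depends only on $\chi$, on $\spt\zeta$ and on $\sup\zeta$. We take $N_k\ge C_{\kappa_k}$, so that this part stays bounded. From now on all constants are independent of $k$, and we often omit this index.

Let $P_k:=\Phi_k\Phi_k^*$. Since $\la(I-u)\Phi,\Phi\ra=\frac12|\Phi\Phi^*-u|^2$, comparison with $\hat u_k$ gives
\[
\Big(\int e_k-E_g\Big)+\kappa_k\int|a_k|^2+\frac{t_k}2\int|P_k-u|^2\le o(t_k)\,.
\]
The first term is nonnegative by Lemma~\ref{lem:crofton}. Hence
\begin{equation}\label{eq:conv}
\int F_k\to E_g\,,\qquad\kappa_k\int|a_k|^2\to0\,,\qquad P_k\to u\ \text{ in }L^2\,.
\end{equation}
Along a subsequence, $G_k\,dx$ converges to a nonnegative matrix-valued measure $\cG$ on $\overline{\B}$. We set $\mu:=\tr\cG$ and $\cT:=\mu I-2\cG$, and note that $\mu\ge\frac12|\nabla u|^2dx$.

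\begin{lemma}\label{lem:mono}
Let $\rho(x):=\frac12(1-|x|^2)$. For all $y\in\overline{\B}$, $0<s<r\le2$ and smooth $\eta\ge0$, we have
\begin{gather}
\frac{\mu(B_s(y))}{s^{n-2}}+2\int_{B_r(y)\setminus\overline B_s(y)}\frac{d\cG(x-y,x-y)}{|x-y|^n}\le\frac{\mu(B_r(y))}{r^{n-2}}+Cr\,,\label{eq:mono}\\
\int\nabla\big(\eta\,(x-y)\big):d\cT\le C\int_{\partial\B}\eta\,,\label{eq:radial}\\
(n-2)\int\eta\,d\mu+\int\rho\,\nabla^2\eta:d\cT\le C\int_{\partial\B}\eta\,.\label{eq:barrier}
\end{gather}
The inequality \eqref{eq:mono} also holds for $G_k\,dx$ and $F_k\,dx$.
\end{lemma}

\begin{proof}
The map $\Phi_k$ is smooth near $\partial\B$. So \eqref{eq:stress} gives, for Lipschitz vector fields $X$,
\begin{equation}\label{eq:poho}
\int_{\B}T:\nabla X=\int_{\partial\B}T(x,X)-2\int_{\B}b\cdot X\,.
\end{equation}
On $\partial\B$, let $p:=G(x,x)\ge0$. The tangential part of $G$ is bounded in terms of $\hat g$. Hence $T(x,x)\le C-p$, and $|T(x,\xi)|\le C\sqrt p\,|\xi|$ for tangent vectors $\xi$. Since $x\cdot(x-y)\ge\frac12|x-y|^2$, it follows that
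\[
T(x,x-y)\le C+C\sqrt p\,|x-y|-\tfrac12p\,|x-y|^2\le C\,.
\]
Taking $X=\eta\,(x-y)$ and letting $k\to\infty$ proves \eqref{eq:radial}. The choice $X=\eta x+\rho\nabla\eta$ proves \eqref{eq:barrier}.

Finally, let $\Theta_k(r):=r^{2-n}\int_{B_r(y)\cap\B}F$, and let $\eta$ approximate the indicator function of $B_r(y)$ in the first choice. Using $|b|\le1+F$, we obtain
\[
\Theta_k'(r)\ge2r^{-n}\int_{\partial B_r(y)\cap\B}G(x-y,x-y)-C-C\Theta_k(r)\,.
\]
Since $\Theta_k(2)\le C$, this shows first that $\Theta_k$ is bounded, and then \eqref{eq:mono}.
\end{proof}

In particular, the density $\Theta(y):=\lim_{r\to0}r^{2-n}\mu(B_r(y))$ exists. We set
\[
\Sigma:=\{y\in\overline{\B}\colon\Theta(y)>0\}\,.
\]

\begin{lemma}\label{lem:eps}
There is $\varepsilon_0>0$ with the following property. Assume that $B_{2r}(y)\subset\B$, $r\le\varepsilon_0$ and $\mu(\overline B_{2r}(y))<\varepsilon_0r^{n-2}$. Then, in $B_{r/2}(y)$, we have $F_k\le Cr^{-2}$ for large $k$, the map $u$ is smooth with $|\nabla u|\le C/r$, and $\mu=\frac12|\nabla u|^2dx$.
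\end{lemma}

\begin{proof}
The sectional curvatures of our Berger spheres lie in $(0,4]$, and the Hessian of $Z\mapsto\la WZ,Z\ra$ on them is uniformly bounded. Where $\Phi_k$ is smooth, Bochner's formula therefore gives $\Delta F\ge-C(1+F^2)$. Schoen's argument \cite{Schoen} uses only this inequality and \eqref{eq:mono}. It yields $F_k\le Cr^{-2}$ in $B_{r/2}(y)$, provided $\Phi_k$ is smooth in $B_r(y)$.

Suppose that $\Phi_k$ has a singular point in $B_r(y)$. By \eqref{eq:mono}, its density is at most $C\varepsilon_0$. Let $\phi$ be the harmonic map on $\S^{j-1}$ given by Theorem~\ref{thm:known}(i). Schoen's estimate, applied to its homogeneous extension away from the singular set, gives $|d\phi|^2\le C\varepsilon_0$. But $\frac12\Delta|d\phi|^2\ge(j-2)|d\phi|^2-4|d\phi|^4$ on $\S^{j-1}$. So $\phi$ is constant if $\varepsilon_0$ is small, a contradiction.

By \eqref{eq:EL}, $|\Delta P_k|\le4V+2\sigma\le4F+2$ is bounded in $B_{r/2}(y)$. With \eqref{eq:conv}, this shows that $P_k\to u$ strongly in $W^{1,2}_{\rm loc}(B_{r/2}(y))$ and that $\mu=\frac12|\nabla u|^2dx$ there. The map $u$ is Lipschitz and weakly harmonic there, hence smooth.
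\end{proof}

Thus $\Sigma\cap\B$ is relatively closed, and $u$ is smooth in $\B\setminus\Sigma$. We record one more consequence. Let $t:=1-|y|$ and $\varepsilon$ be small and positive, and assume that $\mu(B_{4t}(y))\le\varepsilon t^{n-2}$. Poincar\'e's inequality and the boundary condition give $\int_{B_t(y)}|u-g(y/|y|)|^2\le C(\varepsilon+t^2)t^n$. Together with the gradient bound of Lemma~\ref{lem:eps}, this implies
\begin{equation}\label{eq:close}
|u(y)-g(y/|y|)|^{n+2}\le C(\varepsilon+t^2)\,.
\end{equation}

\subsection{No concentration at the boundary}

\begin{proposition}\label{prop:boundary}
We have $\Sigma\cap\partial\B=\emptyset$.
\end{proposition}

\begin{proof}
Suppose that $\Theta(y)>0$ at a boundary point, say $y=-e_n$.

\smallskip
\noindent\textit{Step 1: choice of the scales.} Let $I(r):=\int_{B_r(y)}\rho\,d\mu$. By \eqref{eq:barrier}, $\mu(B_{r/2}(y))\le Cr^{-2}I(r)+Cr^{n-1}$. Hence
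\[
cr^n\le I(r)\le Cr^{n-1}\qquad\text{for small }r\,.
\]
Let $\gamma(R):=\max\{R^{n-3/2},R^{n+1/2}\}$. Choose $r_j>0$ at which the function $r\mapsto I(r)/\gamma(jr)$ exceeds half of its supremum. This supremum is finite and at least $I(1/j)\ge cj^{-n}$, while for $r\ge r_0$ the function is at most $C(r_0)j^{-n-1/2}$. Therefore $r_j\to0$. Since $\gamma$ is submultiplicative,
\begin{equation}\label{eq:doubling}
I(Rr_j)\le2\gamma(R)I(r_j)\qquad\text{for all }R>0\,.
\end{equation}

\smallskip
\noindent\textit{Step 2: two blow-ups.} Set $\Omega_j:=(\B-y)/r_j$ and $\rho_j:=r_j^{-1}\rho(y+r_j\,\cdot)$, so that $\rho_j\to x_n$ locally uniformly. Let
\[
\lambda_j^2:=r_j^{1-n}I(r_j)\in[cr_j,C]\,,\qquad\cG_j:=r_j^{2-n}\cG(y+r_j\,\cdot)\,.
\]
Along a subsequence, $\lambda_j$ converges, $\cG_j\rightharpoonup\cG_0$ and $\lambda_j^{-2}\rho_j\cG_j\rightharpoonup\tilde\cG$. We denote the traces of these measures by $\mu_j,\mu_0,\tilde\mu$, and set $\tilde\cT:=\tilde\mu I-2\tilde\cG$.

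By \eqref{eq:mono}, $\cG_0x=0$ and $\mu_0(B_R)=\Theta(y)R^{n-2}$. By \eqref{eq:radial}, $\int((n-2)\eta+x\cdot\nabla\eta)\,d\mu_0\le0$ for test functions $\eta\ge0$. Equality holds for radial $\eta$, and hence for all $\eta$, since each is dominated by a radial one. Thus $\mu_0$ is homogeneous of degree $n-2$.

By \eqref{eq:doubling}, $\tilde\mu(\overline B_1)\ge1$ and $\tilde\mu(B_R)\le2\gamma(R)$. Rescaling \eqref{eq:barrier} and using $r_j^2/\lambda_j^2\to0$, we find
\begin{equation}\label{eq:super}
\int\nabla^2\eta:d\tilde\cT\le0\qquad\text{for all }0\le\eta\in C_c^\infty(\R^n)\,.
\end{equation}

It suffices to prove that
\begin{equation}\label{eq:claim}
\tilde\cG(x,x)=0\,.
\end{equation}
Indeed, for radial $\eta$, \eqref{eq:super} then reads $\int(\eta''+\frac{n-3}{|x|}\eta')\,d\tilde\mu\le0$. So the radial measure on $\R^{n-2}$ which gives mass $\tilde\mu(B_R)$ to the ball of radius $R$ is superharmonic, and $R^{2-n}\tilde\mu(B_R)$ is nonincreasing. This quantity is at most $2R^{1/2}$ for $R\le1$. Hence $\tilde\mu=0$, a contradiction.

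If $\lim\lambda_j>0$, then $\tilde\cG$ is a multiple of $x_n\cG_0$, and \eqref{eq:claim} holds. We therefore assume that $\lambda_j\to0$. Then $x_n\mu_0=0$. For a small $\varepsilon>0$, fixed below, the set
\[
\Sigma_0:=\{x\colon\mu_0(\overline B_s(x))\ge\varepsilon s^{n-2}\text{ for all }s>0\}
\]
is a closed cone in $\{x_n=0\}$. By a covering argument, its $s$-neighborhood has volume at most $C_Rs^2$ in $B_R$. In particular $\mathcal H^{n-1}(\Sigma_0)=0$.

\smallskip
\noindent\textit{Step 3: $\tilde\mu$ is carried by $\Sigma_0$.} Let $u^j:=u(y+r_j\,\cdot)$, and let $g^j$ be the same rescaling of $g(x/|x|)$. Locally $|\nabla g^j|+|\nabla^2g^j|\le Cr_j=o(\lambda_j)$. The maps $u^j-g^j$, extended by zero, are bounded in $W^{1,2}_{\rm loc}$, and they tend weakly to $0$ because $x_n\mu_0=0$.

Let $x\notin\Sigma_0$ with $x_n\ge0$. By \eqref{eq:mono}, for large $j$ all small balls centered in $\overline\Omega_j$ near $x$ have density ratio at most $C\varepsilon$. By Lemma~\ref{lem:eps} and \eqref{eq:close}, in a fixed neighborhood of $x$ we then have $\mu_j=\frac12|\nabla u^j|^2dx$ inside $\Omega_j$, and $|u^j-g^j|$ is as small as we wish if $\varepsilon$ is small. Testing the harmonic map equation with $\eta^2(u^j-g^j)$, for $\eta$ supported in this neighborhood, gives
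\begin{equation}\label{eq:cacc}
\int_{\Omega_j}\eta^2|\nabla u^j|^2\le C\int_{\Omega_j}|\nabla\eta|^2|u^j-g^j|^2+C_\eta r_j^2\,.
\end{equation}

Let $c_j$ be the mean of $u^j-g^j$ over $B_{1/2}(e_n)$, and set $v_j:=(u^j-g^j)/(\lambda_j+|c_j|)$, extended by zero. By \eqref{eq:doubling},
\[
\int_{B_R\cap\Omega_j}\rho_j|\nabla v_j|^2\le C\gamma(R)+o(1)\,.
\]
We apply the weighted Poincar\'e inequality \cite{BS}, in which the gradient is multiplied by the distance to the boundary, in the convex sets $B_R\cap\Omega_j$. It shows that $v_j$ is bounded in $L^2_{\rm loc}(\R^n)$. By \eqref{eq:cacc}, $v_j$ is also bounded in $W^{1,2}_{\rm loc}(\R^n\setminus\Sigma_0)$. Moreover $|\Delta v_j|\le C(|\nabla u^j|^2+r_j)/\lambda_j\to0$ in $L^1_{\rm loc}(\{x_n>0\})$. So a weak limit $v$ is harmonic in $\{x_n>0\}$ and vanishes on $\{x_n=0\}\setminus\Sigma_0$.

Extend $v$ by odd reflection. It is harmonic outside $\Sigma_0$ and belongs to $L^2_{\rm loc}(\R^n)$. Let $\eta$ be a test function which is odd in $x_n$, and let $\chi_s$ be a cutoff function of the $s$-neighborhood of $\Sigma_0$. Then $|\Delta(\chi_s\eta)|\le C/s$ on a set of volume $Cs^2$, so $\int v\,\Delta(\chi_s\eta)\to0$ as $s\to0$. Hence $v$ is harmonic in $\R^n$. The mean value inequality and H\"older's inequality give, for every $z$ and as $R\to\infty$,
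\[
|\nabla v(z)|^2\le C\Big(R^{-n}\int_{B_R}|\nabla v|^{1/2}\Big)^4\le CR^{-n-1}\int_{B_R}|x_n||\nabla v|^2\le CR^{-1/2}\to0\,.
\]
Thus $v=0$, and in particular $|c_j|=o(\lambda_j)$. By Rellich's theorem and \eqref{eq:cacc}, $\lambda_j^{-1}\nabla u^j\to0$ in $L^2$ locally away from $\Sigma_0$. As $\rho_j=0$ on $\partial\Omega_j$, it follows that $\spt\tilde\mu\subset\Sigma_0$.

\smallskip
\noindent\textit{Step 4: proof of \eqref{eq:claim}.} By \eqref{eq:super}, the distribution $\dv\dv\tilde\cT$ is a measure, and it is supported in $\{x_n=0\}$. Testing it with $x_n^2\eta$ gives $\tilde\cT_{nn}=0$, that is, $2\tilde\cG_{nn}=\tilde\mu$. The block of $\tilde\cT$ tangent to $\R^{n-1}$ is therefore $(I-S)\tilde\mu$, where $S\ge0$ and $\tr S=1$. In particular $I-S\ge0$.

Fix $0\le\phi\in C_c^\infty(0,\infty)$, and test with functions which, near $\{x_n=0\}$, have the form $\phi(|x'|)f(x'/|x'|)$, where $x'\in\R^{n-1}$. We obtain
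\[
\Big|\int\frac{\phi(|x|)}{|x|^2}\,(I-S):\nabla^2_{\S^{n-2}}f\Big(\frac x{|x|}\Big)\,d\tilde\mu\Big|\le C\|f\|_{C^1(\S^{n-2})}\,.
\]
Let $\lambda$ be the radial projection of $\phi|x|^{-2}\tilde\mu$ onto $\S^{n-2}$. Let $\bar S(\omega)$ be the corresponding conditional mean of $I-S$ on the ray through $\omega$, restricted to $T_\omega\S^{n-2}$. Since $\Sigma_0$ is a negligible cone, $\lambda$ is singular. Proposition~\ref{prop:BKR}, applied in charts, shows that $\bar S(\omega)$ has a unit null vector $\xi\in T_\omega\S^{n-2}$ for $\lambda$-a.e.\ $\omega$. Since $I-S\ge0$, we get $S(\xi,\xi)=1$, and thus $S=\xi\otimes\xi$, at almost every point of the ray. Hence $S(x,x)=0$ holds $\phi\tilde\mu$-a.e. As $\phi$ is arbitrary, \eqref{eq:claim} follows.
\end{proof}

By \eqref{eq:mono}, the density ratios of $\mu$ are now uniformly small on small balls near $\partial\B$. So $\Sigma$ is a compact subset of $\B$ by Lemma~\ref{lem:eps}, and $u$ is continuous up to $\partial\B$ by \eqref{eq:close}. Being a continuous weakly harmonic map with smooth boundary values, $u$ is smooth in $\overline{\B}\setminus\Sigma$.

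\subsection{The interior estimates}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the above notation. Fix $\delta>0$ with $\Sigma\subset B_{1-6\delta}$. By Lemma~\ref{lem:eps}, for large $k$ we have
\begin{equation}\label{eq:collar}
F_k\le C\qquad\text{in }\{1-6\delta\le|x|\le1-\delta\}\,.
\end{equation}
We set
\[
B':=B_{1-4\delta}\,,\qquad\mathcal A:=\{1-4\delta\le|x|\le1-3\delta\}\,,\qquad U_0:=\Gamma*(\mathbf 1_{B'}F)\,,\qquad Y:=\int_{B'}U_0F\,.
\]
For each $k$, the number $Y$ is finite because $F\in L^2_{\rm loc}$.

\smallskip
\noindent\textit{Step 1: the gauge.} Given a test form $\xi\in C_c^\infty(\B)$, write $\xi=dq+d^*\alpha$, with $q=0$ on $\partial\B$ and $\|\alpha\|_{L^\infty}\le C\|\xi\|_{C^1}$. We have $\dv a=0$ and $\|da\|_{L^1}\le C$, and the tangential trace of $a$ is $a(\hat g)$. Therefore $|\int a\cdot\xi|\le C\|\xi\|_{C^1}$. The form $a-d^*\big(\Gamma*(\mathbf 1_{B_{1-\delta}}da)\big)$ is harmonic in $B_{1-\delta}$, and hence bounded in $B_{1-2\delta}$. By \eqref{eq:collar},
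\[
\big|a-d^*\big(\Gamma*(\mathbf 1_{B'}da)\big)\big|\le C\ \text{ in }B_{1-2\delta}\,,\qquad|\nabla\Phi|\le C\ \text{ in }\mathcal A\,.
\]
For $y\in B'$ and $R\le4$, we split $\mathbf 1_{B'}da$ into its parts inside and outside $B_{2R}(y)$. To the first part we apply \eqref{eq:coulomb} and $|da|\le F$. By \eqref{eq:mono}, the second part contributes at most $C/R$ to $|a|$ in $B_R(y)$. Thus
\begin{equation}\label{eq:gauge}
\int_{B'\cap B_R(y)}|\nabla\Phi|^2\le C\int_{B'\cap B_{2R}(y)}U_0F+CR^{n-2}\,.
\end{equation}

\smallskip
\noindent\textit{Step 2: the $L^2$ bound.} Let $\varphi$ be a smooth function with
\begin{equation}\label{eq:adm}
0\le\varphi\le1\ \text{ in }\B\,,\qquad\|\varphi\|_{C^2(\mathcal A)}\le1\,,\qquad T:\nabla^2\varphi\ge0\ \text{ in }B'\,.
\end{equation}
We apply \eqref{eq:key0} with $\zeta=(1+\varphi)\zeta_0$. Here $\zeta_0$ is a fixed cutoff function equal to $1$ on $B'$ and supported in $B_{1-3\delta}$, while $\chi=1$ on $B_{1-2\delta}$.

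Then $U\ge U_0$, and $U\le C$ in $\mathcal A$ by \eqref{eq:collar}. Hence the integrals over $\mathcal A$ in \eqref{eq:key0} are bounded. Moreover $\|s\|_{L^2}^2+\|U\|_{L^2(\B)}^2\le C(1+Y)$. By \eqref{eq:gauge} and the choice of $N_k$, it follows that $\mathcal R\le C+C\sigma Y$. Finally, $4U|b||\nabla\varphi|\le|\nabla\varphi|^2|\nabla\Phi|^2+4\sigma U^2$. We conclude that
\begin{equation}\label{eq:master}
\int_{B'}U_0\,T:\nabla^2\varphi\le\int_{B'}|\nabla\varphi|^2|\nabla\Phi|^2+C+C\sigma Y\,,
\end{equation}
with $C$ independent of $k$ and $\varphi$.

Take $\varphi=t|x|^2$ with $t$ small. Then $T:\nabla^2\varphi=2(n-2)tF$, and \eqref{eq:gauge} gives
\[
tY\le Ct^2Y+C+C\sigma Y\,.
\]
Fixing $t$ small and recalling that $\sigma_k\to0$, we obtain, for large $k$,
\begin{equation}\label{eq:Y}
Y+\int_{B'}|\nabla\Phi_k|^2\le C\,.
\end{equation}

\smallskip
\noindent\textit{Step 3: the dimension of $\Sigma$.} Suppose that $\dim_{\mathcal H}\Sigma>n-4$. By Frostman's lemma, there are $\beta\in(0,1)$ and a nonzero measure $\nu$ on $\Sigma$ with $\nu(B_R(x))\le R^{n-4+\beta}$ for all $x$ and $R$. Set
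\[
M(r):=\int r^{2-n}\int_{B'\cap B_r(y)}U_0F\,dx\,d\nu(y)\,,\qquad M^*(r):=\sup_{R\ge r}M(R)<\infty\,.
\]
For $r\in(0,1]$, let $\ell=\ell(x,y):=(|x-y|^2+r^2)^{1/2}$ and
\[
\varphi_0(x):=\frac{3^\beta}\beta-\int\int_{\ell}^3R^{3-n}\,dR\,d\nu(y)\,,\qquad\text{so that}\qquad\nabla\varphi_0=\int\frac{x-y}{\ell^{\,n-2}}\,d\nu(y)\,.
\]
We have $0\le\varphi_0\le3^\beta/\beta$ in $\B$ and $\|\varphi_0\|_{C^2(\mathcal A)}\le C$. Furthermore,
\[
T:\nabla^2\varphi_0=(n-2)\int\frac{r^2F+2G(x-y,x-y)}{\ell^{\,n}}\,d\nu(y)\ge c\,r^{2-n}\,\nu(B_r(x))\,F\,.
\]
So $\varphi=t\varphi_0$ satisfies \eqref{eq:adm} for small $t$, uniformly in $r$, and the left-hand side of \eqref{eq:master} is at least $ctM(r)$.

For the right-hand side, the Cauchy--Schwarz inequality gives
\[
|\nabla\varphi_0|^2\le\int\ell^{\,4-n-\beta/2}\,d\nu\int\ell^{\,2-n+\beta/2}\,d\nu\le C\int\ell^{\,2-n+\beta/2}\,d\nu\,.
\]
Decomposing into dyadic annuli and using \eqref{eq:gauge}, we infer
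\[
\int_{B'}|\nabla\varphi_0|^2|\nabla\Phi|^2\le C\sum_{R\in\{r,2r,4r,\dots\},\ R\le4}R^{\beta/2}\big(1+M(2R)\big)\le C\big(1+M^*(r)\big)\,.
\]
Thus $ctM(r)\le Ct^2M^*(r)+C$ for all $r\le1$, while $M(R)\le C$ for $R\ge1$ by \eqref{eq:Y}. Fixing $t$ small, we conclude that $M^*(r)\le C$, uniformly in $r$ and $k$.

In $B_r(y)$ we have $U_0\ge c\int_{B'}(|z-y|+r)^{2-n}F(z)\,dz$. Letting $k\to\infty$, Fatou's lemma gives, for $r<\delta$,
\[
\int\frac{\mu(B_r(y))}{r^{n-2}}\Big(\int_{B'}\frac{d\mu(z)}{(|z-y|+r)^{n-2}}\Big)\,d\nu(y)\le C\,.
\]
For each $y\in\Sigma$ we have $\Theta(y)>0$, so the integrand tends to $+\infty$ as $r\to0$. This contradicts Fatou's lemma and proves \eqref{eq:dim}.

\smallskip
\noindent\textit{Step 4: the lift.} By \eqref{eq:Y} and \eqref{eq:conv}, the first $m+1$ components of $\Phi_k$ subconverge weakly in $W^{1,2}(B')$ to a map $\hat u\in W^{1,2}(B';\S^{2m+1})$ with $h\circ\hat u=u$. In the shell $\{1-6\delta\le|x|\le1\}$ the map $u$ is smooth, and it has a smooth lift $\hat v$ which extends $\hat g$. The overlap of this shell with $B'$ is simply connected, so there $\hat u=e^{i\vartheta}\hat v$ for a real function $\vartheta\in W^{1,2}$ \cite{BZ}. Cutting off $\vartheta$ joins the two lifts, and shows that $u\in\Lg$.

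Hence $E_g\le E(u)\le\lim E(u_k)=E_g$. So $u$ is a minimizer and $u_k\to u$ strongly. It is stationary, because $\Lg$ is invariant under compactly supported diffeomorphisms of $\B$. Finally, everything above applies to any given minimizer, regarded as a constant sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relaxed}]
(i) A smooth extension of $g$ has a smooth lift, which equals $\hat g$ on $\partial\B$ after multiplication by a smooth phase. So smooth extensions belong to $\Lg$, and $\hat g$ extends smoothly. Since $\S^{2m+1}$ is $2$-connected, every $W^{1,2}$ extension of $\hat g$ is a strong limit of smooth extensions \cite[Theorem 1 bis]{Bet}. Composing with $h$, as in \cite{GLZ}, shows that the smooth extensions of $g$ are strongly dense in $\Lg$. Thus $\min\overline E=E_g$, and the claims follow from Theorem~\ref{thm:main}.

(ii) Write $x=(x',x'')\in\C^2\times\R^{n-4}$, and let $\hat u_*:=x'/|x'|$ and $u_*:=h\circ\hat u_*$. By \cite{CG} and Fubini's theorem, $u_*$ minimizes the energy among all $W^{1,2}$ maps with its boundary values, on every ball centered at $0$. On $\B$ it is the only such minimizer. Indeed, any other one, extended by $u_*$, would be minimizing on a larger ball. It would thus be analytic outside a closed set of codimension three, and so equal to $u_*$.

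By \cite{BZ}, there are smooth maps $\hat g_j\colon\partial\B\to\S^3$ converging to $\hat u_*$ in $W^{1,2}(\partial\B)$. Since $n-1>2$, we can change their homotopy class on a small ball at an arbitrarily small cost, so we may assume that they extend smoothly. Let $u_j$ be any minimizer of $\overline E$ for the datum $h\circ\hat g_j$.

Interpolate linearly between $\hat u_*$ and $\hat g_j$ in a thin shell, and project onto $\S^3$ as in Lemma~\ref{lem:apriori}. This shows that $\limsup E(u_j)\le E(u_*)$, and hence $u_j\to u_*$ strongly in $W^{1,2}$. The maps $u_j$ are stationary, so by \cite{Evans} the convergence is locally uniform in $\B\setminus\{x'=0\}$. For large $j$ and all $|x''|\le\frac12$, the restriction of $u_j$ to $\{|x'|=\frac12\}\times\{x''\}$ is therefore homotopic to the Hopf map. So the ball $\{|x'|\le\frac12\}\times\{x''\}$ contains a singular point of $u_j$. Projecting onto the $x''$ variables, we see that the singular set of $u_j$ has positive $\mathcal H^{n-4}$-measure.
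\end{proof}

\begin{thebibliography}{99}

\bibitem{Bet} \textsc{Bethuel, F.} The approximation problem for Sobolev maps between two manifolds. \textit{Acta Math. 167} (1991), 153--206.

\bibitem{BBC} \textsc{Bethuel, F., Brezis, H., and Coron, J.-M.} Relaxed energies for harmonic maps. In \textit{Variational methods (Paris, 1988)}. Birkh\"auser, 1990, 37--52.

\bibitem{BZ} \textsc{Bethuel, F., and Zheng, X.} Density of smooth functions between two manifolds in Sobolev spaces. \textit{J. Funct. Anal. 80} (1988), 60--75.

\bibitem{BS} \textsc{Boas, H. P., and Straube, E. J.} Integral inequalities of Hardy and Poincar\'e type. \textit{Proc. Amer. Math. Soc. 103} (1988), 172--176.

\bibitem{BKR} \textsc{Bogachev, V. I., Krylov, N. V., and R\"ockner, M.} On regularity of transition probabilities and invariant measures of singular diffusions under minimal conditions. \textit{Comm. Partial Differential Equations 26} (2001), 2037--2080.

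\bibitem{Brezis} \textsc{Brezis, H.} Some of my favorite open problems. \textit{Rend. Lincei Mat. Appl. 34} (2023), 307--335.

\bibitem{CG} \textsc{Coron, J.-M., and Gulliver, R.} Minimizing $p$-harmonic maps into spheres. \textit{J. Reine Angew. Math. 401} (1989), 82--100.

\bibitem{DWW} \textsc{Dai, Z., Wang, H., and Wang, W.} Finiteness of singularities for higher-weight axially symmetric minimizers of the relaxed Dirichlet energy. arXiv:2611.07414 (2026).

\bibitem{Evans} \textsc{Evans, L. C.} Partial regularity for stationary harmonic maps into spheres. \textit{Arch. Rational Mech. Anal. 116} (1991), 101--113.

\bibitem{GGZ} \textsc{Gianocca, M., Guerra, A., and Ziener, D.} Minimizing tangent maps into complex projective space. arXiv:2610.13214 (2026).

\bibitem{GHY} \textsc{Giaquinta, M., Hong, M.-C., and Yin, H.} A new approximation of relaxed energies for harmonic maps and the Faddeev model. \textit{Calc. Var. Partial Differential Equations 41} (2011), 45--69.

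\bibitem{GMS} \textsc{Giaquinta, M., Modica, G., and Sou\v cek, J.} The Dirichlet energy of mappings with values into the sphere. \textit{Manuscripta Math. 65} (1989), 489--507.

\bibitem{GLZ} \textsc{Guerra, A., Lamy, X., and Zemas, K.} Some lifting and approximation properties for maps in $W^{1,2}(\mathbb B^3;\mathbb S^2)$. arXiv preprint (May 2026).

\bibitem{HKL} \textsc{Hardt, R., Kinderlehrer, D., and Lin, F.-H.} Stable defects of minimizers of constrained variational principles. \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5} (1988), 297--322.

\bibitem{HL} \textsc{Hardt, R., and Lin, F.-H.} A remark on $H^1$ mappings. \textit{Manuscripta Math. 56} (1986), 1--10.

\bibitem{HLP} \textsc{Hardt, R., Lin, F.-H., and Poon, C.-C.} Axially symmetric harmonic maps minimizing a relaxed energy. \textit{Comm. Pure Appl. Math. 45} (1992), 417--459.

\bibitem{HR} \textsc{Hardt, R., and Rivi\`ere, T.} Connecting topological Hopf singularities. \textit{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 2} (2003), 287--344.

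\bibitem{Hed} \textsc{Hedberg, L. I.} On certain convolution inequalities. \textit{Proc. Amer. Math. Soc. 36} (1972), 505--510.

\bibitem{KS} \textsc{Karpukhin, M., and Stern, D.} Existence of harmonic maps and eigenvalue optimization in higher dimensions. \textit{Invent. Math. 236} (2024), 713--778.

\bibitem{Lin} \textsc{Lin, F.-H.} Mapping problems, fundamental groups and defect measures. \textit{Acta Math. Sin. (Engl. Ser.) 15} (1999), 25--52.

\bibitem{Luck} \textsc{Luckhaus, S.} Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \textit{Indiana Univ. Math. J. 37} (1988), 349--367.

\bibitem{Mar} \textsc{Martinazzi, L.} A note on $n$-axially symmetric harmonic maps from $B^3$ to $S^2$ minimizing the relaxed energy. \textit{J. Funct. Anal. 261} (2011), 3099--3117.

\bibitem{Morrey} \textsc{Morrey, C. B.} \textit{Multiple integrals in the calculus of variations}. Springer, 1966.

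\bibitem{Riv23} \textsc{Rivi\`ere, T.} Harmonic maps from $S^3$ to $S^2$ with low Morse index. \textit{J. Differential Geom. 125} (2023), 173--185.

\bibitem{Riv26} \textsc{Rivi\`ere, T.} Gauge symmetry breaking in the asymptotic analysis of self dual Yang--Mills--Higgs $SU(2)$ monopoles. arXiv:2604.06026 (2026).

\bibitem{Schoen} \textsc{Schoen, R.} Analytic aspects of the harmonic map problem. In \textit{Seminar on nonlinear partial differential equations}. Springer, 1984, 321--358.

\bibitem{SU82} \textsc{Schoen, R., and Uhlenbeck, K.} A regularity theory for harmonic maps. \textit{J. Differential Geom. 17} (1982), 307--335.

\bibitem{SU83} \textsc{Schoen, R., and Uhlenbeck, K.} Boundary regularity and the Dirichlet problem for harmonic maps. \textit{J. Differential Geom. 18} (1983), 253--268.

\bibitem{SU84} \textsc{Schoen, R., and Uhlenbeck, K.} Regularity of minimizing harmonic maps into the sphere. \textit{Invent. Math. 78} (1984), 89--100.

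\bibitem{Xin} \textsc{Xin, Y. L.} Some results on stable harmonic maps. \textit{Duke Math. J. 47} (1980), 609--613.

\end{thebibliography}

\end{document}
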